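\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\co{\colon\thinspace}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P}

\title[Infinitely many disjoint Lagrangian spheres]{Some closed symplectic manifolds contain infinitely many disjoint Lagrangian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd $n\geq 3$ we find a closed, simply connected symplectic $2n$-manifold containing infinitely many pairwise disjoint Lagrangian spheres (for even $n$ the intersection form rules this out). The manifolds can be taken to be projective Calabi--Yau manifolds with K\"ahler forms; when $n=3$, Schoen's threefold with a very general K\"ahler form is an example. In dimension six any finitely presented group can also be prescribed as the fundamental group. The spheres form a single orbit of a symplectomorphism which has no periodic points, and so we also obtain such symplectomorphisms on simply connected closed manifolds of all even dimensions at least six. The construction starts from the irrational torus dynamics that Usher found in elliptic surfaces, and passes to a hypersurface in a product of such surfaces on which this dynamics is present at every point.
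\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian sphere $L$ in a closed symplectic $2n$-manifold $(X,\omega)$ has normal bundle $T^*S^n$. If $n$ is even it therefore has self-intersection $\pm2$, so disjoint Lagrangian spheres are linearly independent in homology and there can be at most $b_n(X)$ of them. If $n$ is odd the self-intersection is zero and this argument gives nothing. Still, for $n\geq 3$ there is no easy way of making new disjoint spheres from old ones: a Lagrangian submanifold $C^1$-close to $L$ is the graph of an exact one-form, and so meets $L$.

The main source of disjoint Lagrangian spheres is algebraic geometry, where a degeneration to a variety with $N$ nodes yields $N$ disjoint vanishing cycles. Such collections are also the input for the symplectic conifold transitions of Smith, Thomas and Yau \cite{STY}, \cite{ST}. The number of nodes is bounded in any given projective family, which leads to the following well-known problem.

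\begin{question}\label{mainq}
Let $(X,\omega)$ be a closed symplectic $2n$-manifold, where $n\geq 3$ is odd. Is there an upper bound for the number of pairwise disjoint Lagrangian spheres in $X$?
\end{question}

The corresponding question for Liouville domains has an affirmative answer under an additional hypothesis.

\begin{theorem}[Seidel \cite{Se14}]
In a Liouville domain of dimension at least four which has $c_1=0$ and admits a dilation over $\C$, the number of pairwise disjoint Lagrangian spheres is bounded.
\end{theorem}

See \cite{GP} for further results of this kind. In the other direction there are large finite collections; for instance Mak and Ruddat \cite{MR} use tropical curves to find more than $300$ disjoint Lagrangian rational homology spheres in a mirror quintic. Infinite disjoint families of Hamiltonian isotopic Lagrangian \emph{tori} appear in the counterexamples to Lagrangian Poincar\'e recurrence \cite{BS}, \cite{Schm}, but these are drawn from continuous families of disjoint tori, which have no analogue for spheres. We know of no earlier counterexample to Question \ref{mainq} in any dimension.

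We will answer Question \ref{mainq} negatively by way of a second, dynamical question: must a symplectomorphism of a closed \emph{simply connected} symplectic manifold have a periodic point? It must if it is symplectically isotopic to the identity, since it is then Hamiltonian and Floer theory provides a fixed point (though there may be only one \cite{JY}). It also must if the Euler characteristic is nonzero \cite{Fu}. The symplectomorphisms without periodic points that we know from the literature, such as irrational translations and skew shifts of tori, all live on manifolds with $b_1>0$; see \cite{ABF} for recent work on the role of the flux. The following definition combines the two questions.

\begin{definition}
A \emph{wandering pair} on a symplectic manifold $(X,\omega)$ consists of a symplectomorphism $\phi\co X\to X$ with no periodic points and a Lagrangian submanifold $L\subset X$, diffeomorphic to the standard sphere, such that the spheres $\phi^k(L)$, $k\in\Z$, are pairwise disjoint.
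\end{definition}

In this paper an \emph{elliptic surface} is a compact K\"ahler surface $E$ with a holomorphic genus-one fibration $\pi\co E\to\CP^1$ which has a holomorphic section and at least one singular fiber, all singular fibers being irreducible and nodal. There are then $12d$ singular fibers for some $d\geq1$, and $E$ is the simply connected manifold $E(d)$; it is a rational surface when $d=1$ (see \cite[Chapters 3 and 8]{GS}). We write $F$ for a regular fiber.

\begin{definition}
A K\"ahler form $\omega$ on an elliptic surface $E$ is \emph{fiber-irrational} if there is $A\in H_2(E;\Z)$ with $A\cdot[F]=0$ and $\int_A\omega\big/\int_F\omega\notin\Q$.
\end{definition}

Given elliptic surfaces $\pi_i\co E_i\to\CP^1$ for $1\leq i\leq m$, where $m\geq2$, and a generic hypersurface $H\subset(\CP^1)^m$ of multidegree $(1,\ldots,1)$, put
\[ X_H=(\pi_1\times\cdots\times\pi_m)^{-1}(H)\subset E_1\times\cdots\times E_m. \]
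Here ``generic'' means transverse to the sets of critical values of the $\pi_i$, in the sense of Definition \ref{transverse}. Then $X_H$ is a complex manifold of dimension $2m-1$. When $m=2$ it is a fiber product of $E_1$ and $E_2$ over $\CP^1$, and if both surfaces are rational it is Schoen's Calabi--Yau threefold \cite{Scho}.

\begin{theorem}\label{main}
Each of the following closed symplectic manifolds carries a wandering pair, and so contains infinitely many pairwise disjoint Lagrangian spheres:
\begin{itemize}
\item[(i)] The manifold $X_H$ with the restriction of $\omega_1\oplus\cdots\oplus\omega_m$, for any $m\geq2$ and any fiber-irrational K\"ahler forms $\omega_i$ on the $E_i$. This manifold is simply connected. If the $E_i$ are rational surfaces then such forms exist, and $X_H$ is projective with trivial canonical bundle.
\item[(ii)] Schoen's threefold, with any K\"ahler form whose cohomology class avoids a certain countable union of proper linear subspaces.
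\item[(iii)] For any finitely presented group $G$, a symplectic six-manifold with fundamental group $G$.
\end{itemize}
\end{theorem}
\begin{proof}
The three parts are proved in Sections \ref{kahler}, \ref{schoen} and \ref{groups}.
\end{proof}

Thus Question \ref{mainq} has a negative answer for every odd $n\geq3$. The question about periodic points is also settled in all dimensions.

\begin{cor}
Some closed simply connected symplectic $2n$-manifold admits a symplectomorphism without periodic points if and only if $n\geq3$.
\end{cor}
\begin{proof}
For $n\geq3$, take the product of the map on Schoen's threefold with the identity of $\CP^{n-3}$. For $n\leq2$ the Euler characteristic is positive, so every homeomorphism has a periodic point \cite{Fu}.
\end{proof}

We record two more consequences. The first shows that, even for integral K\"ahler forms, the number of disjoint Lagrangian spheres cannot be bounded in terms of the underlying projective manifold.

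\begin{cor}\label{conseq}
Let $X_H$ and $\omega=(\omega_1\oplus\cdots\oplus\omega_m)|_{X_H}$ be as in Theorem \ref{main}(i), with the $E_i$ rational.
\begin{itemize}
\item[(a)] For every $N$ there is an integral K\"ahler form on $X_H$ admitting $N$ pairwise disjoint Lagrangian spheres.
\item[(b)] The group $\pi_0\mathrm{Symp}(X_H,\omega)$ contains the wreath product $\Z\wr\Z$, and in particular a free abelian group of infinite rank.
\end{itemize}
\end{cor}

Irrationality of the symplectic class is essential to our method of producing infinitely many spheres at once. We therefore leave open the version of Question \ref{mainq} for general Liouville domains, as well as the following.

\begin{question}
If $(X,\omega)$ is closed of dimension at least six and $[\omega]\in H^2(X;\Q)$, is there a bound, depending on $\omega$, for the number of pairwise disjoint Lagrangian spheres?
\end{question}

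\subsection{Summary of the construction}
Our starting point is an idea of Usher \cite{U}. The neck of a symplectic sum of four-manifolds along square-zero tori is a three-torus with closed characteristics. Usher showed that one can often perturb the class of the symplectic form so that the characteristics wind irrationally, as in Zehnder's example \cite{Ze}, and he deduced that the Hofer--Zehnder capacity is infinite. (See \cite{Be} for a recent application to other capacities.) We use a different feature of the same flow. After one trip around the neck, a symplectic two-torus comes back to itself, together with a whole product neighborhood $T^2\times D$, translated by an irrational amount. So there is a Hamiltonian diffeomorphism $g$ of the four-manifold $W$ which has no periodic points in $T^2\times D$. If moreover $\Delta$ is a Lagrangian disc ending on a suitable circle of the torus, then the discs $g^k(\Delta)$ are pairwise disjoint inside $T^2\times D$.

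Outside $T^2\times D$ the map $g$ has fixed points, and we have no control over how the discs intersect. The remedy is to take several factors. We find a closed symplectic submanifold $M$ of codimension two in $W_1\times\cdots\times W_m$, invariant under $g_1\times\cdots\times g_m$, such that \emph{every point of $M$ has at least one coordinate in the good region $T^2\times D$}. That coordinate prevents the point from being periodic. The product of the discs is a Lagrangian $2m$-ball, from which $M$ cuts out a sphere, and the same coordinate separates this sphere from its iterates.

When $m=2$, $M$ is topologically the sum of $W_1\times T^2$ and $T^2\times W_2$ along a four-torus, and the sphere is the union of two solid tori, one on each side. Individual Lagrangian spheres of this shape are familiar from fiber products of elliptic surfaces, see \cite{ST}. The use of an irrational rotation to keep the iterates of a Lagrangian apart occurs, for tori, in \cite{BS} and \cite{Schm}.

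The Calabi--Yau examples require rational elliptic surfaces. These have finite Hofer--Zehnder capacity \cite[Theorem 1.2]{U}, and so contain no irrational neck. However, an immersed neck is enough for our purposes, and there is one lying over a figure-eight in the base of the elliptic fibration.

\subsection{Outline of the paper}
Section \ref{blocks} supplies the four-dimensional input, namely $g$ and $\Delta$. Section \ref{hyp} constructs $M$ and its wandering pair. Section \ref{compare} shows that, when the factors are elliptic surfaces, $M$ is symplectomorphic to $X_H$. Section \ref{examples} deduces Theorem \ref{main} and Corollary \ref{conseq}(a). The Appendix proves Corollary \ref{conseq}(b), and is the only place where we use Floer theory.

\section{Translating a torus irrationally}\label{blocks}

Let $T^2=\R^2/\Z^2$ have coordinates $(x,y)$, and let $D_r=\{w=p+\sqrt{-1}q\in\C:|w|<r\}$.

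\begin{definition}
A \emph{block} is a closed connected symplectic four-manifold $(W,\omega)$ together with:
\begin{itemize}
\item[(B1)] an embedding $\iota\co T^2\times D_r\to W$ with $\iota^*\omega=\kappa\,dx\wedge dy+dp\wedge dq$ for some constant $\kappa>0$;
\item[(B2)] a symplectomorphism $g$ of $W$ such that $g(\iota(x,y,w))=\iota(x+a,y+b,w)$, where $a$ and $b$ are constants and $a\notin\Q$;
\item[(B3)] an embedded closed Lagrangian disc $\Delta\subset W$ which meets the image of $\iota$ in $\iota(\{x=0,\ w\in[0,r)\})$ and has boundary $\iota(\{x=0,\ w=0\})$.
\end{itemize}
\end{definition}

These conditions persist when $r$ is decreased.

\begin{ex}
Near the neck of a sum along square-zero tori, the perturbed form of \cite[Section 2]{U} can be written as
\[ \kappa\,(dx-a\,dt)\wedge(dy-b\,dt)+ds\wedge dt, \]
where $t\in\R/\Z$ and $s$ is the normal coordinate, and we may suppose that $a\notin\Q$. Up to the choice of sign convention, the Hamiltonian $s$ generates $\partial_t+a\partial_x+b\partial_y$. Cut it off to a compactly supported function of $s$. The time-one map then satisfies (B2), where $\iota$ is given near $s=t=0$ by the coordinates $(x-at,\,y-bt,\,s+\sqrt{-1}t)$.
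\end{ex}

In this example, parallel transport of the torus once around the neck is an irrational translation. We now find a loop with essentially this property in the base of any fiber-irrational elliptic surface.

Recall that the $\omega$-orthogonal complements to the fibers of $\pi\co E\to\CP^1$ define a connection over the regular values, with symplectic parallel transport. An embedded path from $\pi(F)$ to a critical value, otherwise passing through regular values, determines a \emph{thimble}. This is an embedded Lagrangian disc over the path, swept out by parallel transport of its boundary, the vanishing cycle in $F$ (see \cite[Section 1]{Se03}).

\begin{lemma}\label{loop}
Let $\omega$ be a fiber-irrational K\"ahler form on an elliptic surface $E$, and let $\kappa=\int_F\omega$. Then there are a thimble $\Delta$, an identification of $(F,\omega|_F)$ with $(T^2,\kappa\,dx\wedge dy)$ taking $\partial\Delta$ to $\{x=0\}$, and a loop $\ell$ of regular values based at $\pi(F)$, such that parallel transport around $\ell$ is Hamiltonian isotopic to a translation $\tau(x,y)=(x+a,y+b)$ with $a\notin\Q$.
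\end{lemma}

\begin{proof}
By Moishezon's normal form (\cite{Mo}, see also \cite[Chapter 8]{GS}), there are paths from $\pi(F)$ to the $12d$ critical values, disjoint except at $\pi(F)$, whose suitably oriented thimbles satisfy $[\partial\Delta_j]=e_1$ for odd $j$ and $[\partial\Delta_j]=e_2$ for even $j$. Here $e_1,e_2$ is a basis of $H_1(F;\Z)$. If $j\equiv k$ mod $2$, then $[\Delta_j]-[\Delta_k]\in H_2(E,F;\Z)$ lifts to a class $A_{jk}\in H_2(E;\Z)$, unique up to multiples of $[F]$.

A class $A$ with $A\cdot[F]=0$ can be represented in the complement of a regular fiber lying over none of the paths. This complement deformation retracts to $F\cup\bigcup_j\Delta_j$, so $A$ is an integer combination of $[F]$ and the $A_{jk}$. Since $\omega$ is fiber-irrational, we can therefore fix $j\equiv k$ mod $2$ with $\int_{A_{jk}}\omega\notin\kappa\Q$. Let $\Delta$ be a thimble whose index has the other parity, and put $\gamma=\partial\Delta$. As $\gamma$ is an essential simple closed curve, there is an area-preserving identification of $F$ with $T^2$ taking $\gamma$ to $\{x=0\}$.

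Let $\ell_i$ be the loop which follows the $i$th path, circles the critical value, and returns. By the Picard--Lefschetz formula \cite[Section 6]{La}, the chain swept out by transporting a one-cycle $v\subset F$ around $\ell_i$ represents
\[ \varepsilon\,(v\cdot\partial\Delta_i)\,[\Delta_i]\in H_2(E,F;\Z), \]
where $\varepsilon$ is a universal sign, and $v$ returns in the class $[v]+\varepsilon(v\cdot\partial\Delta_i)[\partial\Delta_i]$. Let $\ell$ be $\ell_j$ followed by the reverse of $\ell_k$, and let $\mu\co F\to F$ be parallel transport around $\ell$. Since $[\partial\Delta_j]=[\partial\Delta_k]$, the area-preserving map $\mu$ acts trivially on $H_1(F;\Z)$. It is therefore symplectically isotopic to the identity, and so is Hamiltonian isotopic to the translation $\tau$ with the same flux \cite[Chapter 10]{MS}. If $\tau$ is translation by $(a,b)$, then any two-chain $C$ in $F$ with $\partial C=\mu(\gamma)-\gamma$ has area $\pm\kappa a$ modulo $\kappa\Z$.

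Let $Z$ be the cylinder swept out by transporting $\gamma$ around $\ell$. Since $\gamma\cdot\partial\Delta_j=\gamma\cdot\partial\Delta_k=\pm1$, it represents $\pm([\Delta_j]-[\Delta_k])$. Hence the cycle $Z-C$ represents $\pm A_{jk}$ modulo $[F]$. The definition of the connection shows that $\omega$ vanishes on $Z$. Thus $\kappa a\equiv\pm\int_{A_{jk}}\omega$ modulo $\kappa\Z$, and $a$ is irrational.
\end{proof}

Let $\mathcal{U}$ be the set of real-linear maps $\C\to\C$ which fix $1$ and have positive determinant. This set is convex and contains the identity.

\begin{lemma}\label{isblock}
In the situation of Lemma \ref{loop}, there are $\iota$ and $g$ which make $(E,\omega,\iota,g,\Delta)$ a block, with $\iota(T^2\times\{0\})=F$. The map $g$ is Hamiltonian and can be supported in any neighborhood of $\pi^{-1}(\ell)$. Moreover, in a suitable affine coordinate on $\CP^1$,
\begin{equation}\label{jet}
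\pi(\iota(x,y,w))=B(x,y)w+O(|w|^2),\qquad B(x,y)\in\mathcal{U}.
\end{equation}
\end{lemma}

\begin{proof}
Parametrize the path under $\Delta$ by $p\geq0$, starting at $\pi(F)$, and extend it to small negative $p$. Choose the affine coordinate so that $\infty\notin\ell$ and so that the path passes through $0$ with velocity $1$ at $p=0$. Parallel transport along the path embeds $T^2\times(-\epsilon,\epsilon)$ as a hypersurface in $E$, and pulls $\omega$ back to $\kappa\,dx\wedge dy$. By the coisotropic neighborhood theorem \cite{Got}, for small $r$ there is an embedding $\iota$ as in (B1) which agrees with this one where $q=0$. Since $\Delta$ is swept out by parallel transport of $\{x=0\}$, (B3) holds once $r$ is small enough.

Along $F$, the vectors $\iota_*\partial_p,\iota_*\partial_q$ form a positive basis of the $\omega$-orthogonal complement to $TF$. This complement is a complex line on which $d\pi$ is a complex-linear isomorphism, and $d\pi(\iota_*\partial_p)=1$. This proves (\ref{jet}).

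It remains to construct $g$. Define a smooth path of symplectic embeddings $j_t\co T^2\to E$, $0\leq t\leq1$, as follows: start at the inclusion $j_0$ of $F$, transport it around $\ell$, and then follow a Hamiltonian isotopy of $F$ so as to end at $j_1=j_0\circ\tau$. The one-form $j_t^*(\omega(\partial_tj_t,\cdot))$ vanishes during the first stage and is exact during the second.

The image of each $j_t$ is a regular fiber, so $d\pi$ gives a smooth family of oriented trivializations of the symplectic normal bundles. At $t=0$ and $t=1$ these differ from the trivializations given by $\iota$ and by $\iota\circ(\tau\times\mathrm{id})$, respectively, by maps into the convex set $\mathcal{U}$. So the latter two are joined by a family of oriented trivializations of the normal bundles of the $j_t$, which become symplectic after rescaling by positive functions. The symplectic neighborhood theorem, applied with the parameter $t$ and relative to $t=0,1$, now gives (for a smaller $r$) a smooth family of symplectic embeddings $\iota_t\co T^2\times D_r\to E$ extending the $j_t$, with
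\[ \iota_0=\iota,\qquad \iota_1=\iota\circ(\tau\times\mathrm{id}). \]
The one-forms $\iota_t^*(\omega(\partial_t\iota_t,\cdot))$ are closed. They are exact on $T^2\times\{0\}$, and hence on $T^2\times D_r$. Cut off a smooth family of primitives outside $T^2\times D_{r/2}$ and push forward by $\iota_t$. This yields a time-dependent Hamiltonian on $E$ whose flow $g_t$ obeys $g_t\circ\iota=\iota_t$ on $T^2\times D_{r/2}$. Take $g=g_1$ and replace $r$ by $r/2$. The support of $g$ lies in the union of the images of the $\iota_t$, which is as close to $\pi^{-1}(\ell)$ as we like.
\end{proof}

\section{Hypersurfaces in products}\label{hyp}

Fix $m\geq2$ and closed symplectic four-manifolds $W_1,\ldots,W_m$, and give their product the sum of the symplectic forms. Poisson brackets are normalized by $\{p,q\}=1$ for the form $dp\wedge dq$.

\subsection{Symplectic preimages}

\begin{definition}
Let $z\co W\to\CP^1$ be a smooth map on a symplectic manifold, and let $S\subset\CP^1$ be finite. The pair $(z,S)$ is \emph{admissible} if, in local holomorphic coordinates on $\CP^1$, the bracket $\{\mathrm{Re}\,z,\mathrm{Im}\,z\}$ is nonnegative everywhere and positive outside $z^{-1}(S)$.
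\end{definition}

A change of holomorphic coordinate multiplies the bracket by a positive function, so this makes sense. For example, the fibration of an elliptic surface with a K\"ahler form, together with its set of critical values, is admissible.

\begin{definition}\label{transverse}
Let $S_1,\ldots,S_m\subset\CP^1$ be finite sets, and let $H\subset(\CP^1)^m$ be the zero set of a nonzero holomorphic section of $\mathcal{O}(1,\ldots,1)$. We call $H$ \emph{transverse to $S_1,\ldots,S_m$} if, for every $I\subset\{1,\ldots,m\}$ and every choice of $s_i\in S_i$ for $i\in I$, the restriction of the section to the slice $\{\zeta:\zeta_i=s_i\text{ for }i\in I\}$ is transverse to zero.
\end{definition}

The extreme cases of this condition say that $H$ is smooth and that $H$ misses $S_1\times\cdots\times S_m$. By Bertini's theorem, the transverse $H$ form a nonempty Zariski open subset of the linear system $\CP^{2^m-1}$. In particular they form a connected set.

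\begin{lemma}\label{preimage}
If $(z_i,S_i)$ is an admissible pair on $W_i$ for each $i$, and $H$ is transverse to $S_1,\ldots,S_m$, then $(z_1\times\cdots\times z_m)^{-1}(H)$ is a transversely cut out symplectic submanifold of codimension two in $W_1\times\cdots\times W_m$.
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\ldots,\xi_m)$ lie in the preimage. Choose holomorphic coordinates near the points $z_i(\xi_i)$ and a local holomorphic defining function $f$ for $H$, and put $h=f(z_1,\ldots,z_m)$. Functions on different factors Poisson commute, and multiplication by $\lambda\in\C$ has real determinant $|\lambda|^2$. Therefore
\[ \{\mathrm{Re}\,h,\mathrm{Im}\,h\}=\sum_{i=1}^m\left|\frac{\partial f}{\partial\zeta_i}\right|^2\{\mathrm{Re}\,z_i,\mathrm{Im}\,z_i\}. \]
Every term is nonnegative. Apply transversality with $I=\{i:z_i(\xi_i)\in S_i\}$ and $s_i=z_i(\xi_i)$. It gives an index $i\notin I$ with $\partial f/\partial\zeta_i\neq0$, and the corresponding term is positive at $\xi$. Hence the Hamiltonian vector fields of $\mathrm{Re}\,h$ and $\mathrm{Im}\,h$ span a symplectic plane at $\xi$. So $dh$ is surjective, and its kernel, being the symplectic complement of this plane, is symplectic.
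\end{proof}

\subsection{The wandering pair}\label{pair}

Now suppose that each $W_i$ is a block. For a single block, choose $0<\rho<r$ and a smooth nonincreasing function $\chi\co[0,\infty)\to[0,1]$ which equals $1$ near $0$ and is positive exactly on $[0,\rho)$. Define
\[ c\co\CP^1\to\CP^1,\qquad c(w)=\frac{\chi(|w|)}{w},\quad c(\infty)=0. \]
The function $R\mapsto\chi(R)/R$ has negative derivative on $(0,\rho)$. So $c$ maps $D_\rho$ onto $\CP^1\setminus\{0\}$ by an orientation-preserving diffeomorphism, and sends everything else to $0$. The \emph{collapse map} of the block is the smooth map $z\co W\to\CP^1$ given by $z(\iota(x,y,w))=c(w)$, and by $z=0$ off the image of $\iota$. By (B1) the pair $(z,\{0\})$ is admissible, and by (B2) we have $z\circ g=z$.

Let $H_0\subset(\CP^1)^m$ be the hypersurface of multidegree $(1,\ldots,1)$ defined by a polynomial
\[ P(\zeta)=-1+\sum_{\varnothing\neq I\subset\{1,\ldots,m\}}c_I\prod_{i\in I}\zeta_i \]
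with all $c_I$ real and positive. Such polynomials are Zariski dense in the linear system, so we may choose $H_0$ transverse to $\{0\},\ldots,\{0\}$. Where $z_i$ is the collapse map of $W_i$, Lemma \ref{preimage} shows that
\[ M=(z_1\times\cdots\times z_m)^{-1}(H_0) \]
is a closed symplectic manifold of dimension $4m-2$.

\begin{prop}\label{wander}
The manifold $M$ carries a wandering pair.
\end{prop}

\begin{proof}
Since $z_i\circ g_i=z_i$, the product $g_1\times\cdots\times g_m$ restricts to a symplectomorphism $\phi$ of $M$. Since $P(0)\neq0$, every $\xi\in M$ has a coordinate $\xi_i$ with $z_i(\xi_i)\neq0$, and this coordinate has the form $\iota_i(x,y,w)$. The $i$th coordinate of $\phi^k(\xi)$ is then
\begin{equation}\label{moved}
\iota_i(x+ka_i,\,y+kb_i,\,w).
\end{equation}
As $a_i$ is irrational, $\phi$ has no periodic points.

Next let $L=M\cap\prod_i\mathrm{int}\,\Delta_i$. By (B3) and the uniqueness of collars, we may identify $\Delta_i$ with the unit disc in $\R^2$ in such a way that, on the collar where $0\leq w\leq\rho$, the coordinate $w$ is a function of the radius with negative derivative. Then $z_i(\xi_i)=u_i(|\xi_i|)$ on the open disc, for a smooth function $u_i\co[0,1)\to[0,\infty)$. This function vanishes near $0$, is nondecreasing, has $u_i'>0$ wherever $u_i>0$, and tends to infinity at $1$. We have
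\[ L=\{\xi:P(u_1(|\xi_1|),\ldots,u_m(|\xi_m|))=0\}. \]
Consider the defining function along a ray from the origin of $\R^{2m}$. On $[0,\infty)^m$ we have $\partial P/\partial\zeta_i\geq c_{\{i\}}>0$. So the function starts at $-1$, is nondecreasing, and tends to infinity as the ray reaches the boundary of the product of discs. Where it vanishes some $u_i$ is positive, and so its radial derivative is positive there. Thus each ray meets $L$ exactly once, transversely, and radial projection is a diffeomorphism $L\to S^{2m-1}$. The symplectic form vanishes on $\prod_i\Delta_i$, so $L$ is a Lagrangian sphere in $M$.

Finally suppose that both $\xi$ and $\phi^k(\xi)$ lie in $L$, and choose $i$ as in the first paragraph. Both $\iota_i(x,y,w)$ and the point (\ref{moved}) belong to $\Delta_i$, so (B3) gives $x=x+ka_i=0$ in $\R/\Z$. Hence $k=0$, and the spheres $\phi^k(L)$ are pairwise disjoint.
\end{proof}

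\section{Comparison with the complex hypersurface}\label{compare}

A collapse map is far from holomorphic, but on an elliptic surface it can be deformed to the fibration through admissible maps. This is all that Moser's argument needs.

\begin{prop}\label{ident}
Let $E_1,\ldots,E_m$ be elliptic surfaces with fiber-irrational K\"ahler forms, made into blocks by Lemma \ref{isblock}. If the radii $\rho$ in the collapse maps are small enough, then $M$ is symplectomorphic to $X_H$, for any $H$ transverse to the sets of critical values.
\end{prop}

\begin{proof}
First consider one surface $E$, with set of critical values $S$, and use the affine coordinate of (\ref{jet}). On the image of $\iota$ define
\[ \pi^s=(1-s)\pi+sw,\qquad 0\leq s\leq1, \]
after decreasing $r$ so that $\pi$ is finite there. This function vanishes on $F$, and its normal derivative is $(1-s)B+s\cdot\mathrm{id}\in\mathcal{U}$. So there are $\delta\in(0,r)$ and $\lambda\in(0,1)$ such that, for all $s$,
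\[ \{\mathrm{Re}\,\pi^s,\mathrm{Im}\,\pi^s\}>0\quad\text{and}\quad|\pi^s|\geq\lambda|w|\quad\text{on }V=\iota(T^2\times D_\delta). \]
Take $\rho<\lambda\delta$ so small that $\{|\pi|\leq\rho\}\subset V$. Then $c\circ\pi^s$ extends by zero to a smooth map on $E$, which forms an admissible pair with $\{0\}$. For $s=1$ this is the collapse map, and for $s=0$ it is $c\circ\pi$.

Next define a smooth family of maps $c_t\co\CP^1\to\CP^1$, $0\leq t\leq1$, by
\[ c_t(\zeta)=\frac{1-t+t\chi(|\zeta|)}{\zeta}. \]
For $t<1$ this is an orientation-preserving diffeomorphism, so $(c_t\circ\pi,c_t(S))$ is admissible. For $t=1$ the pair is $(c\circ\pi,\{0\})$, since $V$ contains no critical points of $\pi$. Also $c_0$ is joined to the identity through M\"obius transformations. Altogether, we have joined $(\pi,S)$ to $(z,\{0\})$ by a smooth path of admissible pairs, along which the finite set consists of $12d$ continuously moving (and eventually coinciding) points.

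Do this for every $i$, obtaining pairs $(z_i^t,S_i^t)$ for $0\leq t\leq1$. Let $\Omega\subset[0,1]\times\CP^{2^m-1}$ consist of those $(t,H')$ for which $H'$ is transverse to $S_1^t,\ldots,S_m^t$. Transversality to finitely many continuously moving compact slices is an open condition, so $\Omega$ is open. Its fiber over each $t$ is nonempty and connected, so $\Omega$ is connected. Choose a smooth path in $\Omega$ from $(0,H)$ to $(1,H_0)$. By Lemma \ref{preimage}, the corresponding preimages form a smooth isotopy of closed symplectic submanifolds of $E_1\times\cdots\times E_m$ from $X_H$ to $M$. Pulling back the ambient form gives a path of cohomologous symplectic forms on $X_H$, and Moser's theorem completes the proof.
\end{proof}

\section{Examples}\label{examples}

\subsection{K\"ahler and Calabi--Yau manifolds}\label{kahler}
Lemma \ref{isblock} and Propositions \ref{wander} and \ref{ident} give the wandering pair of Theorem \ref{main}(i). We check the remaining assertions of that part.

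The manifold $H$ is simply connected: it is $\CP^1$ if $m=2$, and the Lefschetz hyperplane theorem applies if $m\geq3$. The map $X_H\to H$ has connected fibers, so $X_H$ is connected, and sections $\sigma_i$ of the $\pi_i$ give a section $\sigma\co H\to X_H$. Let $U\subset H$ be the set of points none of whose coordinates is a critical value. Its preimage $X_U\subset X_H$ is a $(T^2)^m$-bundle over $U$. The map $\pi_1(X_U)\to\pi_1(X_H)$ is onto, because the complement of $X_U$ is a proper analytic subset. Now $\pi_1(X_U)$ is generated by $\sigma_*\pi_1(U)$ together with loops in the $m$ torus factors of a fiber. The first of these subgroups dies in $\sigma(H)$.

To treat the $i$th torus factor, choose $j\neq i$ and fix the remaining $m-2$ coordinates at generic values. The resulting slice of $H$ is a smooth curve of bidegree $(1,1)$, that is, the graph $\zeta_j=\nu(\zeta_i)$ of a M\"obius transformation. Using $\sigma_j\circ\nu\circ\pi_i$ in the $j$th place and the constant values of the sections in the remaining places, we obtain a map $E_i\to X_H$. It takes a generic fiber of $E_i$ to the $i$th factor of a fiber over $U$. Since $E_i$ is simply connected, the loops in this factor die as well. Thus $X_H$ is simply connected.

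If $E_i$ is rational then its canonical bundle is $\pi_i^*\mathcal{O}(-1)$. So when all the $E_i$ are rational, $X_H$ is an anticanonical divisor in a projective manifold and has trivial canonical bundle. A rational elliptic surface has $b_2=10$ and $h^{2,0}=0$, so its K\"ahler cone is open in $H^2(E_i;\R)$. A K\"ahler class fails to be fiber-irrational only if its restriction to the rank-nine lattice $[F]^\perp$ is proportional to a rational functional. Such classes lie in a countable union of two-dimensional subspaces, and so fiber-irrational forms exist. This proves Theorem \ref{main}(i).

\begin{proof}[Proof of Corollary \ref{conseq}(a)]
Choose $N$ disjoint $\omega$-Lagrangian spheres. Perturbing the $\omega_i$ gives K\"ahler forms $\omega'$ on $X_H$ with rational class which are arbitrarily $C^\infty$-close to $\omega$. The spheres have dimension at least three, so on a fixed tubular neighborhood of their union $\omega'-\omega=d\beta$ with $\beta$ small. Cut $\beta$ off away from the spheres. Then $\omega'-d\beta$ agrees with $\omega$ near the spheres, and it is isotopic to $\omega'$ by Moser's theorem. So $\omega'$, and an integral multiple of it, admits $N$ disjoint Lagrangian spheres.
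\end{proof}

\subsection{Schoen's threefold}\label{schoen}
Let $m=2$ and let $E_1,E_2$ be rational. Then $X_H$ has $b_2=h^{1,1}=19$ \cite{Scho}, and its nef cone is the sum of the pullbacks of the nef cones of $E_1$ and $E_2$ \cite{GM}. Passing to interiors, every K\"ahler class on $X_H$ is the restriction of $[\omega_1\oplus\omega_2]$ for some K\"ahler forms $\omega_i$ on $E_i$. By Section \ref{kahler}, the pairs of classes for which some $\omega_i$ fails to be fiber-irrational lie in a countable union of subspaces of dimension $12$. The images of these are proper subspaces of $H^2(X_H;\R)$. Cohomologous K\"ahler forms are symplectomorphic, so Theorem \ref{main}(ii) follows from Theorem \ref{main}(i).

\subsection{Prescribing the fundamental group}\label{groups}
Let $G$ be finitely presented. By \cite[Theorem 4.1]{Gom} and its addendum, there is a closed symplectic four-manifold $X_G$ with fundamental group $G$ which contains a square-zero symplectic torus $T$ such that $\pi_1(T)\to G$ is trivial. Let $E$ be a rational elliptic surface, made into a block by Lemma \ref{isblock}. Choose a regular fiber $F'$ away from $\Delta$, the image of $\iota$, and the support of $g$. After rescaling $X_G$, form the symplectic sum $W_1$ of $E$ and $X_G$ along $F'$ and $T$, altering $E$ only near $F'$. Extending $g$ by the identity makes $W_1$ a block. The complement of a regular fiber in $E$ is simply connected, so $\pi_1(W_1)=G$.

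Put $W_2=E$ and form $M$ as in Section \ref{pair}. It carries a wandering pair by Proposition \ref{wander}. Here $H_0$ is the graph of a M\"obius transformation $\nu$ with $\nu(0)\neq0$. Cut $\CP^1$ along a circle separating $0$ from $\nu^{-1}(0)$, and take preimages under $z_1\co M\to\CP^1$. Each collapse map is a trivial $T^2$-bundle over $\CP^1\setminus\{0\}$, so we obtain
\[ M\cong(W_1^0\times T^2)\cup_{T^2\times T^2\times S^1}(T^2\times W_2^0), \]
where $W_i^0$ is the complement of an open tubular neighborhood of $\iota_i(T^2\times\{0\})$. Since $W_2^0$ is simply connected, van Kampen's theorem shows that $\pi_1(M)$ is obtained from $\pi_1(W_1^0)\times\Z^2$ by killing the factor $\Z^2$ and the meridian of the torus. Hence $\pi_1(M)\cong\pi_1(W_1)=G$, proving Theorem \ref{main}(iii).

\section*{Appendix: Proof of Corollary \ref{conseq}(b)}

Write $X=X_H$ and $n=2m-1\geq3$. Since $X$ is simply connected with $c_1=0$, its Lagrangian spheres and symplectomorphisms admit $\Z$-gradings, unique up to the shifts $[e]$, $e\in\Z$, and its symplectic isotopies are Hamiltonian. We use two facts from the literature.
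\begin{itemize}
\item[(1)] The Dehn twist along a Lagrangian sphere $K$ has a grading which is trivial outside a neighborhood of $K$ containing the support, and which sends a graded lift $\tilde K$ to $\tilde K[1-n]$ \cite[Section 5]{Se00}.
\item[(2)] A spin Lagrangian submanifold with vanishing Maslov class and with $H^1(K;\Q)=H^2(K;\Q)=0$ has well-defined $\Z$-graded Floer cohomology. This is invariant under graded Hamiltonian isotopy of either argument, and $HF^*(\tilde K,\tilde K)$ is nonzero and concentrated in degrees $0,\ldots,n$ \cite{FOOO}.
\end{itemize}
By (2), a graded Lagrangian sphere in $X$ is not Hamiltonian isotopic to any nontrivial shift of itself. Detecting Dehn twists by such shifts is an idea of Seidel \cite{Se00}; compare the abelian subgroups of finite rank in \cite{MR}.

Let $(\phi,L)$ be a wandering pair, let $\theta_0$ be a Dehn twist along $L$, and let $\theta_k=\phi^k\theta_0\phi^{-k}$, a Dehn twist along $L_k=\phi^k(L)$. Any finitely many of the $\theta_k$ can be isotoped to have disjoint supports, so their mapping classes commute. Together with $\phi$ they define a homomorphism
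\[ \Z\wr\Z=\Big(\bigoplus_{k\in\Z}\Z\Big)\rtimes\Z\longrightarrow\pi_0\mathrm{Symp}(X,\omega). \]

Suppose that $\psi=\prod_{|k|<N}\theta_k^{n_k}$ is symplectically isotopic to the identity, and set $n_N=0$. Arrange that the twists are supported in disjoint neighborhoods of their spheres, away from $L_N$. By (1), $\psi$ has a grading which sends $\tilde L_k$ to $\tilde L_k[(1-n)n_k]$ for $-N<k\leq N$. This graded symplectomorphism is isotopic to some shift $[e]$, so by (2) we have $(1-n)n_k=e$ for all these $k$. Taking $k=N$ gives $e=0$, and hence every $n_k$ vanishes.

Thus the kernel of our homomorphism meets $\bigoplus_k\Z$ trivially. Both subgroups are normal, so they commute. But $\bigoplus_k\Z$ is its own centralizer in $\Z\wr\Z$, and therefore the kernel is trivial. \qed

\begin{thebibliography}{FOOO}
\bibitem[ABF]{ABF} M. S. Atallah, M. Bator\'eo, and B. Ferreira, \emph{Remarks on periodic points, flux, and the mean index in symplectic dynamics}, arXiv:2610.02539.
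\bibitem[Be]{Be} G. Beiner, \emph{The ECH and alternative ECH capacities of closed symplectic 4-manifolds}, arXiv:2608.19042.
\bibitem[BS]{BS} F. Bro\'ci\'c and E. Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence}, preprint, 2024.
\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.
\bibitem[Fu]{Fu} F. B. Fuller, \emph{The existence of periodic points}, Ann. of Math. \textbf{57} (1953).
\bibitem[GP]{GP} S. Ganatra and D. Pomerleano, \emph{A log PSS morphism with applications to Lagrangian embeddings}, J. Topol. \textbf{14} (2021).
\bibitem[Gom]{Gom} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995).
\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, AMS, 1999.
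\bibitem[Got]{Got} M. Gotay, \emph{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. \textbf{84} (1982).
\bibitem[GM]{GM} A. Grassi and D. Morrison, \emph{Automorphisms and the K\"ahler cone of certain Calabi--Yau manifolds}, Duke Math. J. \textbf{71} (1993).
\bibitem[JY]{JY} H. Jiao and H. Yuan, \emph{Hamiltonian diffeomorphisms with one or two fixed points}, arXiv:2612.09909.
\bibitem[La]{La} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology \textbf{20} (1981).
\bibitem[MR]{MR} C. Y. Mak and H. Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, Forum Math. Sigma \textbf{8} (2020).
\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, third edition, Oxford Univ. Press, 2017.
\bibitem[Mo]{Mo} B. Moishezon, \emph{Complex surfaces and connected sums of complex projective planes}, Lecture Notes in Math. 603, Springer, 1977.
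\bibitem[Schm]{Schm} J. Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint, 2024.
\bibitem[Scho]{Scho} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988).
\bibitem[Se00]{Se00} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000).
\bibitem[Se03]{Se03} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology \textbf{42} (2003).
\bibitem[Se14]{Se14} P. Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, Invent. Math. \textbf{197} (2014).
\bibitem[ST]{ST} I. Smith and R. Thomas, \emph{Symplectic surgeries from singularities}, Turkish J. Math. \textbf{27} (2003).
\bibitem[STY]{STY} I. Smith, R. Thomas, and S.-T. Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. \textbf{62} (2002).
\bibitem[U]{U} M. Usher, \emph{Many closed symplectic manifolds with infinite Hofer--Zehnder capacity}, Trans. Amer. Math. Soc. \textbf{364} (2012).
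\bibitem[Ze]{Ze} E. Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, in Periodic solutions of Hamiltonian systems and related topics, Reidel, 1987.
\end{thebibliography}

\end{document}
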